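\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\tY}{\widetilde Y}
\newcommand{\bX}{\overline X}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ku}{Ku}

\title[Cubic fourfolds containing a plane over nonclosed fields]
{Rationality of cubic fourfolds containing a plane over nonclosed fields}
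\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a smooth cubic fourfold over a field $k$ of characteristic zero,
containing a plane defined over $k$. If $X$ is rational over $k$, we show that
the lattice of surfaces defined over $k$ is admissible. Conversely, if this
lattice is admissible, then $X$ is rational over an extension of odd degree.
Singh's criterion over $\CC$ therefore extends to all fields without proper
extensions of odd degree. A real cubic fourfold containing a real plane is
rational over $\RR$ exactly when its real locus is connected and its
Galois-invariant algebraic lattice is admissible. Admissibility of the invariant
lattice is necessary for every smooth cubic fourfold over $k$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Projection from a plane in a cubic fourfold gives a quadric surface bundle.
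Hassett \cite{Has99} used its sections to construct rational cubics, and Auel,
Bernardara, Bolognesi and V\'arilly-Alvarado \cite{ABBV} found rational examples
with no section. All these cubics have an associated K3 surface, a condition
expressed by the \emph{admissibility} of their algebraic lattice
\cite{Has00,Kuz,AT}.

Iritani's blow-up formula \cite{It} and the atoms of Katzarkov, Kontsevich, Pantev
and Yu \cite{KK} made it possible to prove irrationality. Gu\'er\'e \cite{Gu},
following \cite{OA}, showed that a rational complex cubic fourfold has the
transcendental lattice of a K3 surface. According to \cite{OA}, the converse
fails in general. Singh \cite{Si}, using \cite{BKK,GvG}, proved the converse in
the presence of a plane: a smooth complex cubic fourfold containing a plane is
rational if and only if its algebraic lattice is admissible.

Over nonclosed fields, rationality criteria are known for several families of
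threefolds \cite{BW,HT,KP}. For a cubic fourfold containing a plane, Hassett's
sufficient condition works over any field by Springer's theorem, and the atoms of
\cite{KK} give obstructions with rational coefficients. Our aim is to extend
Singh's equivalence.

Let $k$ be a field of characteristic zero with absolute Galois group $G$. For a
smooth cubic fourfold $X$ over $k$, put $\bX=X_{\bar k}$, and let $A(X)$ be the
image of $\CH^2(X)$ in the lattice $A(\bX)=\CH^2(\bX)$. Thus
$A(X)\subset A(\bX)^G$. Admissibility is recalled in \S2.1.

\begin{theorem}\label{main}
Let $X$ be a smooth cubic fourfold over $k$ containing a plane defined over $k$.
\begin{enumerate}
\item If $X$ is rational over $k$, then $A(X)$ is admissible.
\item If $A(X)$ is admissible, then $X$ is rational over a finite extension of
$k$ of odd degree.
\end{enumerate}
In particular, if $k$ has no proper extension of odd degree, then
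\[X\text{ is rational over }k\quad\Longleftrightarrow\quad A(X)\text{ is admissible}.\]
\end{theorem}

The case $k=\CC$ is \cite[Theorem~1.1]{Si}. The equivalence also covers all real
closed fields, and the fixed field of a $2$-Sylow subgroup of any $G$. We do not
know whether the extension in (2) can be omitted for every $k$. The main step
towards (1) needs no plane.

\begin{theorem}\label{nec}
If a smooth cubic fourfold $X$ is rational over $k$, then $A(\bX)^G$ is
admissible.
\end{theorem}

Over $\RR$ we obtain a criterion that does not mention real cycles. It is an
analogue of Comessatti's theorem for surfaces.

\begin{corollary}\label{real}
A smooth real cubic fourfold $X$ containing a real plane is rational over $\RR$
if and only if $X(\RR)$ is connected and $A(X_\CC)^G$ is admissible.
\end{corollary}

Remark~\ref{example} gives cubics with real locus $\PP^4(\RR)$ that are rational
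over $\CC$ and irrational over $\RR$.

\medskip\noindent\textbf{Outline of Proof.}
For sufficiency, we deform $X$ together with a cycle until its lattice has rank
three. The cycle lets us rescale the quadratic form of the plane projection and
compute its Witt class over $k$. In the theta characteristic case of \cite{Si},
this yields a point of odd degree on an octic K3 surface. In the Verra case, the
Verra fourfold has the required Clifford class only up to an element of $\Br(k)$.
We correct this by passing to a fibration in intersections of two quadrics.

For necessity, the transcendental lattice is not enough, since it does not
determine the Galois action on algebraic classes. We follow the whole topological
K-group through a weak factorization, using the Stokes decomposition of the
quantum connection. The compatibility with blow-ups that this requires, and the
Riemann--Hilbert approach to it, were proposed by Iritani \cite[\S3]{ItICM}. Shen
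and Shoemaker \cite{SS} established the asymptotic statement when only exceptional
curves are counted. We prove the form that we need in dimension at most four.

\medskip\noindent\textbf{Outline.}
Section~2 treats lattices, Clifford classes and Stokes decompositions.
Sections~3.1--3.4 prove sufficiency, Section~3.5 proves necessity, and Section~3.6
deals with real cubics.

\section{Preliminaries}

\subsection{Cubic fourfolds and lattices}
Over $\CC$, the lattice $A(X)$ is $H^4(X,\ZZ)\cap H^{2,2}(X)$ by \cite{BS,Vo}. Let
$H$ be the square of the hyperplane class. For $x\in A(\bX)$ put
\[\delta(x)=3x^2-(x\cdot H)^2.\]
This is a quadratic form on $A(\bX)/\ZZ H$. A sublattice containing $H$ is
\emph{admissible} if it contains $x$ such that $\delta(x)$ is not divisible by
$4$, by $9$, or by an odd prime congruent to $2$ modulo $3$. The saturation of
$\langle H,x\rangle$ then has the same property, so this agrees with
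\cite[\S2.1]{Si}.

If $P$ is a plane, then $\langle H,P\rangle$ is primitive and $\delta(P)=8$. Put
$Q=H-P$. By \cite[Corollary~8.14]{YY}, a primitive sublattice of rank three
containing $H$ and $P$ has a basis $H,P,R$ with Gram matrix
\[M_{\tau,n}=\begin{pmatrix}3&1&0\\1&3&\tau\\0&\tau&2n\end{pmatrix},\]
where $0\le\tau\le4$, $n\ge2$ and $(\tau,n)\ne(3,2),(4,2),(4,3)$. Its determinant
is $16n-3\tau^2$. It is admissible exactly when $\tau$ or $n$ is odd.

The next lemma is an instance of the descent theory of \cite{CT}.

\begin{lemma}\label{descent}
Suppose that $X$ contains a line $\ell$ defined over $k$, and that every class in
$H^3_{\rm nr}(X,\QQ/\ZZ(2))$ comes from $k$. Then $A(X)=A(\bX)^G$.
\end{lemma}
\begin{proof}
We use \'etale motivic cohomology. The pair $(\bX,\bar\ell)$ has no cohomology
with finite coefficients in degrees at most three. So
$H^i(\bX,\bar\ell;\ZZ(2))$ is uniquely divisible for $i\le3$. Moreover
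$H^4(\bX,\bar\ell;\ZZ(2))=H^4(\bX,\ZZ(2))$, because $H^4(\bar\ell,\ZZ(2))=0$ and
$H^3(\bar\ell,\ZZ(2))=\bar k^*$ lifts to $\bX$. By Hochschild--Serre, every
invariant class in $H^4(\bX,\ZZ(2))$ lifts to $H^4(X,\ZZ(2))$. The exact sequence
\[0\to\CH^2(X)\to H^4(X,\ZZ(2))\to H^3_{\rm nr}(X,\QQ/\ZZ(2))\to0\]
of \cite{Kahn} shows that the lift is a cycle plus a constant class. Constant
classes vanish over $\bar k$.
\end{proof}

\subsection{Clifford classes of quadric surface bundles}
The bundle $\operatorname{Bl}_PX\to\PP^2$ is defined by a quadratic form $\varphi$
of rank four with values in $\OO(1)$. Let $C$ be its discriminant sextic. By the
Jacobian criterion, $\varphi$ has corank at most two everywhere, and $C$ is smooth
at points of corank one. At a point of corank two, the derivative of $\varphi$
defines a pencil of binary forms on the kernel without base points, and $C$ has a
node.

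Let $B\to\PP^2$ be the discriminant double cover, $h$ the pullback of a line, and
$\mathcal B_0$ the even Clifford algebra. Write $\alpha$ for its Brauer class on
the smooth locus of $B$. By \cite[Theorem~4.3]{Kuz},
\begin{equation}\label{ku}
\Ku(X)\simeq D^b(\PP^2,\mathcal B_0),
\end{equation}
and this is $D^b(B,\alpha)$ if $C$ is smooth. The proof consists of mutations of
the decomposition for a quadric bundle, so it works over $k$; see \cite{ABB}.

For quadratic forms over fields, including Springer's theorem, Pfister neighbours
and Milnor's exact sequence, we refer to \cite{EKM}. A form of dimension four is
determined up to similarity by its even Clifford algebra \cite[\S15]{KMRT}. We
also use two theorems on systems of quadrics.
\begin{itemize}
\item Two quadratic forms vanish on a common subspace of dimension two if their
generic linear combination has Witt index at least two \cite{Am}.
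\item The base locus of a net of quadrics in $\PP^5$ has a zero-cycle of degree one
if the generic member has one \cite{CTL}.
\end{itemize}

\subsection{Stokes decompositions}
In this subsection and the next, $k\subset\CC$. Let $Y$ be a smooth projective
$k$-variety of pure dimension at most four, possibly geometrically disconnected.
Put $\cH(Y)=H^{\rm even}(Y_\CC,\CC)$, and let $\cH_k(Y)$ be the span of the cycles
defined over $k$. The Poincar\'e pairing is nondegenerate on $\cH_k(Y)$, since
homological and numerical equivalence agree in these dimensions \cite{Lie}.

Let $\Lambda(Y)$ be the topological group $K^0(Y_\CC)$ modulo torsion, with its
unimodular Euler form $\chi$. Let $\Lambda_k(Y)$ consist of the classes whose
Chern character lies in $\cH_k(Y)$. The Chern character also gives
$\Lambda(Y)_\CC$ a \emph{Hodge grading}, in which $H^{p,q}$ has degree $p-q$.

Call $Y$ \emph{convergent} if its genus-zero invariants, on a fixed basis of
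$\cH(Y)$, satisfy
\[|\langle a_1,\dots,a_n\rangle_\beta|\le n!\,c^{\,n+\deg\beta}\]
for some $c$. Set the Novikov variables equal to one. The big quantum product
$\star_\sigma$ is then holomorphic on its domain $U\subset\cH(Y)$ of absolute
convergence, and $U_k=U\cap\cH_k(Y)$ is nonempty and connected. The quantum
connection is the system
\[z\partial_as+a\star_\sigma s=0,\qquad
z\partial_zs=z^{-1}\mathrm{Eu}\star_\sigma s-\mu s,\]
where $\mathrm{Eu}$ is the Euler field and $\mu=i-\frac12\dim Y$ on $H^{2i}$. The
$\hG$-framing identifies its solution space with $\Lambda(Y)_\CC$, by
\[s_x=S(\sigma,z)z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(x),\qquad
\Ch=\textstyle\sum_i(2\pi\mathrm i)^i\operatorname{ch}_i.\]
Here $S$ is the standard fundamental solution, with classical part
$e^{-\sigma/z}$. The pairing $(s_x(e^{-\pi\mathrm i}z),s_y(z))$ is a fixed nonzero
multiple of $\chi(x,y)$; see \cite{GGI}. For $\sigma\in U_k$, the $z$-equation
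preserves $\cH_k(Y)$, its orthogonal complement and the Hodge grading. Indeed, the
sum of the virtual classes over a Galois orbit of curve classes is defined over
$k$.

For a solution $s$ and an eigenvalue $u$ of $\mathrm{Eu}\star_\sigma$, put
\[e_s(\theta)=\limsup_{\rho\to0}\rho\log\|s(\rho e^{\mathrm i\theta})\|,\qquad
e_u(\theta)=-\operatorname{Re}(ue^{-\mathrm i\theta}).\]
Call $\theta\in\RR$ \emph{generic} if the numbers $e_u(\theta)$ are distinct. For
such $\theta$, the formal block diagonalization of the $z$-equation is summable on
a sector containing $[\theta,\theta+\pi]$ \cite[Chapter~8]{Bal}. Hence
$\Lambda(Y)_\CC=\bigoplus_uV_u$, where $\dim V_u$ is the multiplicity of $u$, and
\begin{equation}\label{growth}
e_s(\theta')=\max\{e_u(\theta'):s\text{ has a nonzero component in }V_u\}
\end{equation}
for $\theta\le\theta'\le\theta+\pi$. In particular, $V_u$ is characterized by
$e_s\le e_u$ at the two endpoints. The pairing formula gives $\chi(V_u,V_v)=0$
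when $e_u(\theta)<e_v(\theta)$.

Say that $(\sigma,\theta)$, with $\sigma\in U_k$, is \emph{split} if $\Lambda(Y)$
is the direct sum of the lattices $\Lambda_u=V_u\cap\Lambda(Y)$. Each $\Lambda_u$
is then unimodular. We call it a \emph{block}, and equip it with $\chi$, the Hodge
grading and the sublattice $\Lambda_u\cap\Lambda_k(Y)$. The following is the usual
behaviour under mutation; compare \cite{GGI,SaSh}.

\begin{lemma}\label{variation}
\leavevmode
\begin{enumerate}
\item If $\theta$ is generic for $\sigma_0$ and for a sufficiently close point
$\sigma$, then $V_u(\sigma_0)$ is the sum of the $V_{u'}(\sigma)$ with $u'$ close
to $u$.
\item Neither splitness nor the isomorphism classes of the blocks depend on
$\theta$.
\item Call $\sigma\in U_k$ \emph{general} if the number of eigenvalues is maximal
there. If one general point is split, then all points of $U_k$ are split, and all
general points have isomorphic blocks.
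\end{enumerate}
\end{lemma}
\begin{proof}
Parallel transport changes $e_s(\theta)$ by $O(|\sigma-\sigma_0|)$. This number is
always one of the $e_u(\theta)$, so the characterization of $V_u$ gives (1).

For (2), let $\theta<\theta'$ be close and separated by one nongeneric direction
$\theta_0$. Group the eigenvalues according to $e_u(\theta_0)$. Passing to
$\theta'$ reverses the order within each group. By \eqref{growth}, the old spaces
$V_u$ split the growth filtration at $\theta'$. A semiorthogonal decomposition is
determined by its filtration. So the new $V_u$ is the mutation of the old one
through the spaces with which it changes order. Mutation through a unimodular
sublattice is an integral isometry, and it respects the Hodge grading and
$\Lambda_k$. This settles increasing $\theta$. That suffices, because translation
by $2\pi$ acts by an automorphism of $\Lambda(Y)$, namely a twist by
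$\pm\omega_Y^{\pm1}$.

The general points form a dense connected open subset of $U_k$, so (3) follows.
\end{proof}

We call $Y$ \emph{split} if it is convergent and all points of $U_k$ are split.
The \emph{blocks of $Y$} are those at a general point.

\subsection{Blocks and birational maps}
Let $b:\tY\to Y$ be the blow-up of a smooth $k$-subvariety $Z$ of pure codimension
$r\ge2$, with normal bundle $N$. Let $j:E\to\tY$ be the exceptional divisor,
$\pi:E\to Z$ the projection, and $p=-[E]$.

\begin{proposition}\label{blowup}
Suppose that $Z$ is split. Then $\tY$ is split if and only if $Y$ is. In that case
the blocks of $\tY$ are those of $Y$ together with $r-1$ copies of those of $Z$.
\end{proposition}

We first recall the formal statement. Let $Y'$ be the disjoint union of $Y$ and
$r-1$ copies of $Z$. Index the copies by $m\in\{0\}$, $\{-1,0\}$ or $\{-1,0,1\}$,
according as $r=2,3,4$. Orlov's functors \cite{Or} give isometric embeddings and a
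decomposition
\begin{equation}\label{orlov}
\Lambda(\tY)=b^*\Lambda(Y)\oplus\bigoplus_mj_*\bigl(\pi^*\Lambda(Z)\otimes\OO_E(m)\bigr).
\end{equation}
It respects the Hodge gradings and the sublattices $\Lambda_k$.

Fix an ample divisor $\omega$ on $Y$ over $k$. On $\tY$ and $Y'$, weight a curve
class $\beta$ by $q^{\omega\cdot\beta}$. We apply \cite[Theorem~5.18]{It}, as
restated in \cite[\S2]{ItN}, and use homogeneity to set the exceptional Novikov
variable equal to one. We obtain a point $\sigma^\circ\in\cH(Y')$, a formal change
of variables $t'=t'(q,t)$ vanishing at the origin and invertible in $t$, and an
isomorphism $\Psi$ over $\CC[[z,q,t]]$. It takes the connection of $\tY$ at $t$ to
that of $Y'$ at $\sigma^\circ+t'$. Put $\Psi^\circ=\Psi|_{q=t=0}$ and
$\log p_m=-\pi\mathrm i(2m+1)/(r-1)$. These data have the following properties.
\begin{enumerate}
\item[(I1)] Modulo $H^{\ge4}$, the $Y$-component of $\sigma^\circ$ is zero, and
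its $m$-th component is $(r-1)p_m-c_1(N)\log p_m$.
\item[(I2)] The $Y$-component and the $m$-th component of
$z^\mu\Psi^\circ z^{-\mu}$ are given by
\begin{align*}
b^*a&\longmapsto\bigl(a+O(z),\ O(z^{r/2})\bigr),\\
j_*(p^l\pi^*a)&\longmapsto\bigl(O(z),\ c_{m,l}\,z^{r/2-l-1}(a+O(z))\bigr)
\qquad(0\le l\le r-2),
\end{align*}
with constants $c_{m,l}$.
\item[(I3)] The point $\sigma^\circ$ lies in $\cH_k(Y')$, and $\Psi^\circ$
respects the subspaces $\cH_k$. Indeed, both are given by universal formulas in
pullbacks, pushforwards and the Chern classes of $N$
\cite[proof of Lemma~10]{ItN}.
\end{enumerate}

Let $L\in\operatorname{End}\cH(\tY)[z^{-1}][[q,t]]$ be the series equal to $1$ at
the origin for which $Lq^{-\omega/z}$ is flat in $q$ and $t$. It has the form
\begin{equation}\label{L}
L=1+L_1z^{-1}+\cdots,\qquad L_1(1)=-t,\qquad\partial_aL_1=-a\star{}.
\end{equation}
Define $L'$ likewise for $Y'$. Flatness of $\Psi$ gives
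\begin{equation}\label{birk}
\Psi L=L'\Psi^\circ.
\end{equation}
This Birkhoff factorization determines $\Psi$, $L$ and $t$ from the right side,
order by order in $(q,t')$. By (I3), it follows that the change of variables
identifies $\cH_k(Y')$ with $\cH_k(\tY)$.

All this holds also when $Z_\CC$ is disconnected. Blow up its components
successively, with independent exceptional variables $\mathfrak q_i$, and compose
the isomorphisms over iterated Laurent series. At $q=0$, the corrections due to
different components have disjoint supports and commute. So the initial data of
the composite are obtained by applying the universal formulas to each component.
By \eqref{birk}, all coefficients of the composite are then Laurent polynomials in
roots of the $\mathfrak q_i$, and we may put $\mathfrak q_i=1$.

The next lemma refines the asymptotics of \cite{SS} by matching them with
$\Psi^\circ$. In it, $s_x$ denotes the framed solution at $q=t=0$ or $q=t'=0$. The
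direction $-3\pi/4$ is generic for the eigenvalues $0$ and $(r-1)p_m$.

\begin{lemma}\label{mellin}
On a sector containing $I=[-3\pi/4,\pi/4]$, there is an isomorphism
$\Psi^\circ_0$ of the $z$-equations, asymptotic to $\Psi^\circ$, such that
\[\Psi^\circ_0s_{b^*x}=s_x,\qquad
\Psi^\circ_0s_{j_*(\pi^*x\otimes\OO(m))}=c_ms_x.\]
The right sides lie in the corresponding summands for $Y'$, and $c_m\in\CC^*$.
\end{lemma}
\begin{proof}
Two-pointed exceptional curves of degree $d$ have virtual dimension
$\dim Z+(r-1)(d+1)$. This exceeds $\dim E\times_ZE$ for $d>1$. So only lines
contribute, and $p\star=p+T$ with $T=j_*\pi^*\pi_*j^*$. Write
$s=z^{-\mu}z^{b^*c_1(Y)}f$ and $\xi=z^{1-r}$. The $z$-equation and the framing
become
\[(\xi\partial_\xi+p+\xi T)f=0,\qquad
f_x=(1+O(\xi))\,\xi^{-p}\,\hG_{\tY}\Ch(x).\]
Let $\rho_i$ be the Chern roots of $N$. For a Laurent polynomial $g$ in
$e^{2\pi\mathrm i\nu}$ with coefficients in $\cH(Z)$, put
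\[W(\nu)=\hG_Z\,\Gamma(-\nu)\prod_i\Gamma(1+\nu+\rho_i),\qquad
J_g=\frac1{2\pi\mathrm i}\int_{\operatorname{Re}\nu=1/2}
\xi^{-\nu}j_*\frac{g(\nu)W(\nu)}{\nu-p}\,d\nu.\]
We continue $J_g$ analytically from its sector of convergence. Since
$\pi_*(\nu-p)^{-1}=\prod(\nu+\rho_i)^{-1}$, we have
$Tj_*(W(\nu)/(\nu-p))=j_*W(\nu-1)$. Shifting the contour past $\nu=0$ gives
\[(\xi\partial_\xi+p+\xi T)J_g=j_*\pi^*\bigl(g(0)\hG_Y|_Z\bigr).\]
Thus both of the following are solutions:
\[b^*\hG_Y+J_1,\qquad
J_g\ \text{ with }g=\Ch(x)(1-e^{2\pi\mathrm i\nu})e^{2\pi\mathrm im\nu}.\]

Their behaviour as $\xi\to0$ is given by the residues at $\nu=0$ and $\nu=p$. We
have $T_{\tY}=b^*T_Y-j_*(\pi^*N/\OO(-1))$ in K-theory. Riemann--Roch for $j$
\cite[\S\S15.3--15.4]{Fu} identifies the leading terms with
$\xi^{-p}\hG_{\tY}$ and $\xi^{-p}\hG_{\tY}\Ch j_*(\pi^*x\otimes\OO(m))$. So these
are the framed solutions for $\OO$ and $j_*(\pi^*x\otimes\OO(m))$. Multiplying the
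first by $b^*\Ch(x)$ gives $f_{b^*x}$.

Now let $z\to0$. Moving the contour to the right expands $J_1$ in
$\xi^{-1},\xi^{-2},\dots$ for $|\arg\xi|<(r+1)\pi/2$. As $r\le4$, this range
includes $\arg z\in I$. For the second solution put $w=p_m/z$. The reflection
formula gives
\[J_g=\int w^{-(r-1)\nu}\,
j_*\frac{\hG_Z\Ch(x)\prod_i\Gamma(1+\nu+\rho_i)}{\Gamma(1+\nu)(\nu-p)}\,d\nu.\]
Barnes' expansion of this Meijer function \cite[\S5.7]{Lu} is locally uniform in
the parameters and valid for $|\arg w|<4\pi/3$. It reads
\[J_g\sim c\,e^{-(r-1)w}\sum_{l\ge0}w^{r/2-l-1}
j_*\bigl(p^lw^{c_1(N)}\hG_Z\Ch(x)(1+O(w^{-1}))\bigr),\qquad c\ne0.\]
Our choice of the indices $m$ ensures $|\arg w|\le5\pi/4$ on $I$.

Apply $\Psi^\circ$ to these expansions. The results are formal solutions for $Y'$,
each lying in the summand singled out by its exponential factor. At $q=0$ such a
solution is $e^{-\sigma^\circ/z}z^{-\mu}z^{c_1}\hG\Ch(x')$ for a unique complex
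class $x'$. Comparing leading terms by (I1) and (I2) gives $x'=x$ in the first
case and $x'=c_mx$ in the second. Here $c_m\ne0$ because $\Psi^\circ$ is
invertible. By \eqref{orlov}, the formulas in the statement define a gauge
transformation, and it is asymptotic to $\Psi^\circ$.
\end{proof}

\begin{lemma}\label{estimate}
The variety $\tY$ is convergent if and only if its product is a convergent series
in $(q,t)$. In that case, for every $\epsilon>0$ there is a neighbourhood of the
origin on which $L$ is holomorphic for $z\ne0$ and
$\|L^{\pm1}\|=O(e^{\epsilon/|z|})$. The same holds for $Y'$ and $L'$.
\end{lemma}
\begin{proof}
Consider invariants with $\omega\cdot\beta=d$ and $n$ insertions from $H^{\ge4}$.
On $\tY$, the sum of $c_1$ and a large multiple of $\omega$ is ample, so the
dimension axiom gives $\deg\beta=O(d+n)$. On $Y'$ it gives $n=O(d)$. Thus, on
$\tY$, the relevant coefficient is a Laurent polynomial of degree $O(d+n)$ in the
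exponentials of the divisor variables. On $Y'$, the coefficient of $q^d$ has
degree $O(d)$ in these exponentials and the remaining variables. The size of the
coefficients of such a polynomial and its supremum on any fixed polydisc differ by
a factor at most exponential in the degree. The first assertion follows.

Restrict to a ray $(\rho q,\rho t)$, and write $L=\sum L^{(n)}\rho^n$ and
$(\omega+\rho t)\star=\omega+\sum_{n\ge1}A_n\rho^n$. Given $\eta\in(0,1)$, let $M$
be the nilpotency order of $\operatorname{ad}\omega$. Shrink the neighbourhood so
that $\|A_n\|\le(\eta^M/2)^n$. Flatness gives
\[(zn+\operatorname{ad}\omega)L^{(n)}=-\sum_{i\ge1}A_iL^{(n-i)}.\]
We have $1+\|(zn+\operatorname{ad}\omega)^{-1}\|\le(1+a/n)^M$, where $a=c/|z|$ and
$c$ is independent of $\eta$. By induction,
\[\|L^{(n)}\|\le2^{-n}\Bigl(\eta^n\prod_{i=1}^n(1+a/i)\Bigr)^M
\le2^{-n}(1-\eta)^{-M(a+1)}.\]
Take $\eta$ small. Finally, $L(z)^{-1}$ is the adjoint of $L(-z)$.
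\end{proof}

\begin{proof}[Proof of Proposition~\ref{blowup}]
Complete the sector of Lemma~\ref{mellin} to a cyclic cover of a punctured disc,
with narrow overlaps around generic directions. By the Hukuhara--Turrittin
theorem, we may choose the cover so that $\Psi^\circ$ has an analytic lift
$\Psi^\circ_i$ on each sector. On an overlap,
$\Psi_i^\circ(\Psi_{i+1}^\circ)^{-1}-1$ is flat and asymptotic to zero, hence
$O(e^{-c/|z|})$ for some $c>0$.

Suppose that $Y'$ is convergent. By Lemma~\ref{estimate}, the cocycle
$L'\Psi_i^\circ(\Psi_{i+1}^\circ)^{-1}L'^{-1}$ is exponentially close to $1$,
uniformly for small $(q,t')$. The Malgrange--Sibuya theorem with parameters
\cite[\S II.6]{Sab} writes it as $F_iF_{i+1}^{-1}$, where $F_i^{\pm1}$ are
holomorphic in $(q,t',z)$ and bounded as $z\to0$.

The matrices $F_i^{-1}L'\Psi_i^\circ$ glue on a punctured disc. At $q=t'=0$ the
result extends invertibly over $z=0$. For small parameters it therefore has a
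holomorphic Birkhoff factorization $RL^\sharp$, with $R$ invertible on the disc,
$L^\sharp$ invertible on $\PP^1\setminus\{0\}$, and $L^\sharp(\infty)=1$. Putting
$\Psi_i=F_iR$, we get
\begin{equation}\label{analytic}
\Psi_iL^\sharp=L'\Psi_i^\circ,\qquad\Psi_i^{\pm1}\text{ bounded as }z\to0.
\end{equation}
The Taylor coefficients of $L^\sharp$ in $(q,t')$ have moderate growth by
\eqref{analytic}, so they are polynomials in $z^{-1}$. Those of $\Psi_i$ then have
asymptotic expansions without negative powers. Uniqueness in \eqref{birk} gives
$L^\sharp=L$. By \eqref{L}, the change of variables and the product of $\tY$
converge. If instead $\tY$ is convergent, apply the same argument to the inverses
of the $\Psi_i^\circ$. It shows that $Y'$ is convergent and again gives
\eqref{analytic}.

The map $\Psi_0^\circ$ commutes with $\omega$ by the projection formula. Hence,
for small $q\ne0$, the map $\Psi_0$ acts on framed solutions by the formulas of
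Lemma~\ref{mellin}. Being bounded with bounded inverse, it preserves $e_s$ near
$I$. Choose $t\in\cH_k(\tY)$ so that the corresponding points are general for
$\tY$, for $Y$ and for each copy of $Z$. The spectra of the summands are disjoint.
So for generic $\theta$ near $-3\pi/4$, the spaces $V_u$ of $\tY$ are the images
under \eqref{orlov} of those of $Y$ and $Z$. Lemma~\ref{variation} completes the
proof.
\end{proof}

\begin{corollary}\label{rationalblocks}
A smooth projective fourfold that is rational over $k$ is split. Each of its
blocks with nontrivial Hodge grading is isomorphic to $\Lambda(S)$, with its
sublattice $\Lambda_k(S)$, for a connected smooth projective surface $S$ over $k$.
\end{corollary}
\begin{proof}
For points, and for curves and surfaces with nef canonical class, the quantum
product is classical. If such a variety is connected over $k$, it is split with a
single block. Projective spaces are convergent \cite{Zi} and split \cite{GGI}.

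Let $D$ be a complex curve of positive genus. On $D\times\PP^1$, only the class of
a fibre contributes to the quantum product, and there are at most two eigenvalues.
This surface is split by the K\"unneth formula at a point of $H^2$. By
Proposition~\ref{blowup} over $\CC$, all complex surfaces of negative Kodaira
dimension are split. For these surfaces $U_\CC=U$, so their forms over $k$ are
split too, with trivial Hodge grading. The same applies to conics.

Every other connected surface over $k$ is obtained from one with nef canonical
class by blowing up closed points. So both assertions hold in dimension at most
two. Now apply Proposition~\ref{blowup} along a weak factorization over $k$
\cite{AKM} starting from $\PP^4$.
\end{proof}

\section{Rationality in \texorpdfstring{$\mathcal C_8$}{C8} over \texorpdfstring{$k$}{k}}

\subsection{Admissible rank-three lattices}
In Sections~3.1--3.3 we assume that $k$ embeds in $\CC$, that $P$ is defined over
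$k$, and that
\begin{equation}\label{star}
A(\bX)=M_{\tau,n},\quad\tau\text{ is even},\quad n\text{ and }[A(\bX):A(X)]
\text{ are odd}.
\end{equation}

A fibre of corank two would give a plane meeting $P$ in a line, hence a
sublattice of rank three and determinant $16<\det M_{\tau,n}$. So $C$ is smooth,
and $B$ is a K3 surface of geometric Picard rank two. All classes pair evenly with
$Q$, so $\varphi$ is anisotropic over $\bar k(\PP^2)$. Since $X$ contains points
and lines over $k$, the filtration by codimension gives the following consequence
of \eqref{star}.
\begin{itemize}
\item[(K)] Every class in the numerical Grothendieck group of $\Ku(\bX)$ has an
odd multiple that comes from $\Ku(X)$.
\end{itemize}

Let $\vartheta$ be the cokernel of $\varphi$, a twist of the odd theta
characteristic of $X$. Identify $C$ with the ramification curve in $B$, and write
$\lambda$ for the coordinates on $\PP^2$.

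\begin{lemma}\label{witt}
There are a curve $D\subset B$ with $[D]\notin\ZZ h+2\NS(\overline B)$, a form $f$
of degree $D\cdot h$, and a symmetric matrix $M(\lambda)$ over $k$ giving a minimal
resolution of $\vartheta(D|_C)$, such that
\[f\varphi=M+\psi\quad\text{in the Witt group of }k(\PP^2)\]
for some $\psi\in W(k)$. If $D\cdot h$ is even, then $\psi=0$.
\end{lemma}
\begin{proof}
Choose an integral curve on $\overline B$ whose class is not in
$\ZZ h+2\NS(\overline B)$. By Tsen's theorem it carries an $\alpha$-twisted sheaf
of rank one. By (K), an odd multiple of the class of this sheaf is represented by
twisted torsion sheaves over $k$. In their support cycle, a curve has even
multiplicity unless $\alpha$ splits over its function field.

Let $D$ be the sum of the curves of odd multiplicity. Discard those preserved by
the covering involution, and all pairs exchanged by it. This changes $[D]$ only by
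a multiple of $h$. Then $D$ maps birationally onto a reduced plane curve $f=0$
not containing $C$.

Along each component of $f=0$, the form $\varphi$ has trivial discriminant and
trivial Clifford class, so it is hyperbolic. Hence $f\varphi$ has no residues away
from $C$. Since $\operatorname{div}(f|_C)=2D|_C$, multiplying the symmetric
pairing on $\vartheta$ by $f$ gives a perfect pairing on $\vartheta(D|_C)$. Its
generic fibre is the residue of $f\varphi$ along $C$.

By \cite[Theorem~B]{Be}, this sheaf has a symmetric minimal resolution $M$ over
$k$. Rescale $M$ so that it induces the same pairing. Then $f\varphi-M$ is
unramified on $\mathbf A^2$, hence equal to a constant $\psi$ by Milnor's exact
sequence. If $\deg f$ is even, both forms take values in an odd twist of $\OO$.
Their first residues along a general line at infinity then vanish, and so
$\psi=0$.
\end{proof}

\subsection{Rationality through theta characteristics}

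\begin{proposition}\label{theta}
If \eqref{star} holds with $\tau=0,4$, then $X$ is rational over an extension of
odd degree.
\end{proposition}
\begin{proof}
By \cite[Proposition~3.6 and its proof]{Si}, $h\cdot\NS(\overline B)$ is even, and
over $\bar k$ the class $\alpha$ comes from an ineffective theta characteristic.
By \cite[Theorem~1.1]{IOOV}, restriction to $C$ identifies
$\NS(\overline B)/(\ZZ h+2\NS(\overline B))\simeq\ZZ/2$ with the kernel of the map
to $\Br(\overline B)$. So exactly two theta characteristics give $\alpha$. They
are twists of $\vartheta$ and $\vartheta(D|_C)$, and the second must be the
ineffective one.

Thus $M$ is a $6\times6$ matrix of linear forms \cite[Proposition~4.2]{Be}. By
Lemma~\ref{witt}, its generic form is the sum of $f\varphi$ and a hyperbolic
plane. The theorem of Colliot-Th\'el\`ene and Levine gives a point of odd degree
on the base locus of this net, which is smooth by \cite[Lemma~3.3]{Si}. Extend $k$
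so that the point is $[1:0:\dots:0]$.

We now use the construction of \cite[Example~4.10]{BKK}. Write the three quadrics
as $x_0\ell_i+r_i$, with $\ell_i,r_i$ in the other five variables. Quadric
reduction at the point gives
\[\Bigl\{\sum\lambda_i\ell_i=\sum\lambda_ir_i=0\Bigr\}\subset\PP^2\times\PP^4.\]
By Witt cancellation, its generic fibre over $\PP^2$ is the quadric $\varphi=0$.
Its projection to $\PP^4$ is defined over $k$, and is birational by
\cite[Lemma~3.4]{Si}.
\end{proof}

\subsection{Rationality through Verra fourfolds}

\begin{proposition}\label{verra}
If \eqref{star} holds with $\tau=2$, then $X$ is rational over an extension of odd
degree.
\end{proposition}
\begin{proof}
\emph{Step 1: a Verra fourfold.}
The lattice $\NS(\overline B)$ has determinant $-\frac14\det M_{2,n}=3-4n$; see
\cite[\S2.2]{Si}. This is odd, so $D\cdot h$ is odd. Therefore
$\deg M_{ij}=(d_i+d_j)/2$ for even integers $d_1,\dots,d_s$.

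Suppose that $s_0$ of the $d_i$ are nonpositive. By minimality, the corresponding
basis vectors span an isotropic subspace. Over $\bar k(\PP^2)$ the anisotropic
part of $M$ has dimension at least three, by Lemma~\ref{witt}. Hence
$s-2s_0\ge3$. A nonzero term of $\det M$ has degree at least $2(s-2s_0)+2s_0$, and
this degree is six. So $M$ is a $3\times3$ matrix of quadrics.

Now $\psi$ has odd dimension. Choose $a\in k^*$ with
$\psi-\langle a\rangle\in I^2(k)$, and let $c\in\Br(k)[2]$ be the Clifford
invariant of this difference. The Verra fourfold
\[V:\quad aw^2+y^tM(\lambda)y=0\]
is smooth because $C$ is. Its projection to $\PP^2_\lambda$ has discriminant cover
$B$ and Clifford class $\alpha+c$. Let $B'$ and $\alpha'$ be the data of the
projection to $\PP^2_y$. A fibre of the second projection of corank at least two
would contain a geometric section of the first, so $B'$ is smooth. Over $\bar k$
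the class $c$ disappears, and \cite[\S2.3 and Proposition~3.7]{Si} shows that
$\alpha'$ vanishes on $\overline{B'}$.

\emph{Step 2: a point on $B'$.}
The category $D^b(B,\alpha+c)$ is the orthogonal in $D^b(V)$ of
\[\OO(-1,0),\ \OO,\ \OO(1,0),\ \OO(0,1),\ \OO(1,1),\ \OO(2,1).\]
We have $\omega_V=\OO(-2,-2)$, and $\OO(1,-1)$ and $\OO(-1,1)$ are acyclic. Use
Serre duality to replace the last object by $\OO(0,-1)$ at the front. Exchange the
first two objects, and then replace $\OO(-1,0)$ by $\OO(1,2)$ at the end. After
exchanging $\OO(1,0)$ and $\OO(0,1)$, we have the collection for the second
projection. Thus $D^b(B,\alpha+c)\simeq D^b(B',\alpha')$ by a Fourier--Mukai
functor over $k$; over $\CC$ this equivalence is known from \cite{CKKM}. Twisting
by $c$ gives
\[\Ku(X)\simeq D^b(B',\alpha'+c).\]
Apply (K) to a class of rank one on $\overline{B'}$. We get a twisted complex of
odd rank, so the $2$-torsion class $\alpha'+c$ is zero. Apply (K) to the class of
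a point and take $c_2$. We get a zero-cycle of odd degree on $B'$, which we move
off the ramification curve.

After an extension of odd degree, $B'$ therefore has an unramified rational point,
say over $y_0=[0:0:1]$. Write $y=(y',t)$ and
\[y^tM(\lambda)y=m_0(\lambda,y')+2t\,m_1(\lambda,y')+t^2g(\lambda).\]
The fibre $\langle a\rangle\perp g$ over $y_0$ is nondegenerate, with trivial
discriminant and Clifford invariant $c$. Replacing $\langle a\rangle$ by $-g$ thus
preserves discriminants and adds $c$ to Clifford classes. Take three new variables
$u$, and put
\[\Phi=y^tM(\lambda)y-g(u).\]
As a quadratic form in $(y,u)$, it has Clifford class $\alpha$ over $k(B)$. As a
quadratic form in $(\lambda,u)$, it has Clifford class zero over $k(B')$.

\emph{Step 3: another model of $X$.}
For fixed $\lambda$, the vector $(y,u)=(y_0,\lambda)$ is isotropic for $\Phi$. Let
$g(\lambda,u)$ denote the bilinear form of $g$. Quadric reduction along this
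vector gives the fourfold
\[Z:\qquad m_0(\lambda,y')=g(u),\qquad m_1(\lambda,y')=g(\lambda,u),\]
where $\lambda\in\PP^2$, $y'\in\PP^1$, and $u$ has bidegree $(1,1)$. Its generic
fibre over $\PP^2$ is a quadric surface with Clifford data $(B,\alpha)$. Hence $Z$
is birational to $X$.

Over $k_1=k(\PP^1)$, the same equations define an intersection of two quadrics in
the $\PP^5$ with coordinates $(\lambda,u)$. Their pencil is
\[\Theta=m_0-g(u)+2t\bigl(m_1-g(\lambda,u)\bigr)=y^tM(\lambda)y-g(u+t\lambda).\]
Its discriminant is the branch sextic of $B'$, restricted to the generic line
through $y_0$. So the intersection is smooth. If it contains a line over $k_1$,
projection from that line shows that $Z$ is rational. By Amer's theorem, it
remains to prove that $\Theta$ has Witt index at least two.

\emph{Step 4: the Witt index.}
Write $k(B')=k_1(t)(\sqrt d)$. Over this field $\Theta$ has trivial discriminant
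and trivial Clifford invariant, so it is hyperbolic. Its anisotropic part over
$k_1(t)$ is therefore a multiple of $\langle1,-d\rangle$. Since its discriminant
is $d$, it has dimension two or six.

Suppose that the dimension is six. Then
$\Theta=\langle1,-d\rangle\otimes\langle a_1,a_2,a_3\rangle$ is a neighbour of an
anisotropic $3$-fold Pfister form $\Pi$. Consider the completion at a closed point
of the $t$-line. If $\Theta$ is nondegenerate at that point, then $\Theta$ is
extended from the residue field, and so is $\Pi$. Otherwise we may take $d$ to be
a uniformizer and the $a_i$ to be units. The second residue of $\Theta$ has
dimension one, so $\langle a_1,a_2,a_3\rangle$ is isotropic over the completion,
and $\Pi$ is hyperbolic there.

By Milnor's exact sequence, $\Pi$ is constant. But the member of the pencil at
$t=\infty$ is nondegenerate and contains the plane $\lambda=0$. So $\Theta$ is
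isotropic over $k_1((t^{-1}))$, and $\Pi$ is hyperbolic. This is a contradiction.
\end{proof}

\subsection{Smooth specialization and higher algebraic rank}
Over a nonclosed field we must deform a cycle, and not only its class.

\begin{lemma}\label{lift}
Let $k$ be finitely generated, and let $X$ contain a plane $P$ over $k$. Let
$x\in A(X)\setminus\langle H,P\rangle$, and let $M$ be the saturation of
$\langle H,P,x\rangle$ in $A(\bX)$. Then $(X,P)$ has a deformation over $k[[t]]$
whose generic fibre $X'$ satisfies $A(\overline{X'})=M$ and $x\in A(X')$.
\end{lemma}
\begin{proof}
Consider the formal neighbourhood of $X$ in the space of cubics containing $P$.
The condition that the de Rham class of $x$ stay in $F^2$ defines a hypersurface
over $k$. By local Torelli, this hypersurface is smooth, and no class in
$A(\bX)\setminus M$ stays in $F^2$ along all of it. There are countably many such
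classes. By Baire's theorem in the $t$-adic topology, some $k[[t]]$-arc in the
hypersurface preserves none of them. For this arc $A(\overline{X'})$ is a
primitive sublattice of $M$. It remains to lift $x$.

Project a K-theory class with second Chern class $x$ to $\Ku(X)$, and use
\eqref{ku}. We may change it by the modules $\mathcal B_0(i)$ and by modules of
finite length supported off $C$. These deform geometrically with $(X,P)$, so they
change $c_2$ only by $\langle H,P\rangle$. Taking syzygies and adding free
summands, we represent the class by a $\mathcal B_0$-module $\cE$ that is locally
free on $\PP^2$ and has rank at least two over $\mathcal B_0$.

We make $\cE$ simple by elementary modifications. Suppose that
$\cE'\subset\cE$ has finite colength and has an endomorphism outside $k$. This
endomorphism is not generically central, since $B$ is normal and geometrically
integral. At a general closed point of $B$, it therefore fails to preserve some
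maximal submodule of the fibre. Replace $\cE'$ by the preimage of that submodule.
This strictly decreases $\operatorname{End}(\cE')\subset\operatorname{End}(\cE)$.

We reach an object of $\Ku(X)$ with endomorphism ring $k$, no negative
self-extensions, and $c_2\equiv x$ modulo $\langle H,P\rangle$. Such objects are
unobstructed wherever their class stays Hodge \cite[Theorem~1.4]{Pe}. This result
is stated over $\CC$, but the vanishing of an obstruction can be tested after
extending scalars. So the object lifts to all orders. By Grothendieck existence it
lifts over $k[[t]]$, and its second Chern class shows that $x\in A(X')$.
\end{proof}

\begin{proposition}\label{suff}
If $X$ contains a plane over $k$ and $A(X)$ is admissible, then $X$ is rational
over an extension of odd degree.
\end{proposition}
\begin{proof}
We may assume that $k$ is finitely generated, because every base change of an
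extension of odd degree has a factor of odd degree. Choose $x\in A(X)$ as in the
definition of admissibility. If $x\cdot Q$ is odd, the generic quadric has a
zero-cycle of odd degree. By Springer's theorem it has a point, and $X$ is
rational over $k$.

Suppose that $x\cdot Q$ is even. On $\langle H,P\rangle+2A(\bX)$ the form $\delta$
is divisible by four, whereas $\delta(x)$ is not. So $\langle H,P,x\rangle$ has
rank three and odd index in its saturation $M_{\tau,n}$. It follows that $\tau$ is
even, and then admissibility makes $n$ odd.

The cubic $X'$ of Lemma~\ref{lift} satisfies \eqref{star}. By
Propositions~\ref{theta} and~\ref{verra}, it is rational over an extension of
$k((t))$ of odd degree. The residue field $k'$ of this extension has odd degree
over $k$. The specialization theorem \cite{KT} holds over every residue field of
characteristic zero, so $X$ is rational over $k'$.
\end{proof}

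\subsection{Necessity and the proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{nec}]
We may assume that $k$ is a finitely generated subfield of $\CC$. By
Corollary~\ref{rationalblocks}, $X$ is split. Let $\sigma_0\in U_k$ be a large
negative multiple of the hyperplane class. The eigenvalues at $\sigma_0$ are $0$,
with multiplicity $24$, and three simple eigenvalues $u_0e^{2\pi\mathrm ij/3}$,
where $u_0>0$ and $j=-1,0,1$.

Gamma conjecture~I holds for $X_\CC$ \cite{GI,SaSh}. It says that $s_\OO$ spans the
solutions of fastest decay in the direction $0$. Rotating $z$ by $\pm2\pi/3$
corresponds to twisting by $\OO(1)$ or $\OO(-1)$. An interval of length $\pi$
centred near $0$ meets each of the three arcs on which one simple eigenvalue gives
the fastest decay. So for such an interval the simple blocks are spanned by
$\OO(-1)$, $\OO$ and $\OO(1)$. A mutation and a twist identify the block
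$\Lambda_0$ with the topological K-group of $\Ku(X_\CC)$, compatibly with
$\Lambda_k(X)$.

By Lemma~\ref{variation}, $\Lambda_0$ is a sum of blocks of $X$. Since
$h^{3,1}(X)=1$, exactly one of them has nontrivial Hodge grading, and its part of
degree two is a line. By Corollary~\ref{rationalblocks}, this block is
$\Lambda(S)$ for a connected surface $S$ over $k$. The geometric components of $S$
have equal geometric genera, with sum one, so $S$ is geometrically connected. The
classes of $\OO_S$ and of a complex point therefore lie in $\Lambda_k(S)$. They
give classes $\kappa_1,\kappa_2\in\Lambda_k(X)$ in the Kuznetsov component with
\[\chi(\kappa_1,\kappa_2)=1,\qquad\chi(\kappa_2,\kappa_2)=0.\]
Let $X_1$ be a very general small deformation of $X_\CC$ on which $A(\bX)^G$ stays
algebraic. Then $A(X_1)=A(\bX)^G$, and $\kappa_1,\kappa_2$ are algebraic on $X_1$.
By \cite[Theorem~3.1]{AT}, the existence of such a pair is equivalent to the
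admissibility of $A(X_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $X$ is rational over $k$, its unramified cohomology is constant. The plane
contains a line over $k$, so $A(X)=A(\bX)^G$ by Lemma~\ref{descent}. Now
Theorem~\ref{nec} gives (1). Part (2) is Proposition~\ref{suff}.
\end{proof}

\subsection{Real cubic fourfolds}
We compute unramified cohomology through the quadric bundle, as is done over $\CC$
in \cite{ACP}.

\begin{proposition}\label{realcycles}
Let $X$ be a smooth real cubic fourfold containing a real plane. If $X(\RR)$ is
connected, then $A(X)=A(X_\CC)^G$.
\end{proposition}
\begin{proof}
Let $\Omega\subset\PP^2(\RR)$ be the open set where $\varphi$ is definite. Its
complement is the image of $(\operatorname{Bl}_PX)(\RR)$, so it is connected. Since
$\varphi$ takes values in $\OO(1)$, every loop in $\Omega$ is contractible in
$\PP^2(\RR)$. By the local description in \S2.2, $\overline\Omega$ is a surface
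with corners, each corner being one quadrant at a node of $C$. Hence
$\overline\Omega$ is a disjoint union of discs. Its preimage
$\Sigma\subset B(\RR)$ is a disjoint union of topological spheres.

Take a class in $H^3_{\rm nr}(X,\QQ/\ZZ(2))$. Subtract a constant so that it
vanishes on the connected set $X(\RR)$. By Lemma~\ref{descent}, it suffices to
show that the class is now zero. By \cite[Theorem~5]{KRS}, it comes from a class
$\gamma\in H^3(K,\QQ/\ZZ(2))$, where $K=\RR(\PP^2)$. The field $\CC(\PP^2)$ has
cohomological dimension two. So this group is $H^3(K,\ZZ/2)$, and $\gamma$ is
determined by its values in $\ZZ/2$ at general real points. These values vanish
outside $\Omega$. They jump across an arc precisely when the residue of $\gamma$
is nonzero on that arc.

The residue along an integral curve $D_0$ dies in the function field of the
quadric over $D_0$. If it is nonzero, there are two possibilities. Either $D_0$
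splits in $B$ and the residue is the Clifford class, or $D_0\subset C$ and the
residue is the class of the conic at the base of the cone. In both cases $\gamma$
jumps exactly along the arcs of $D_0(\RR)\cap\overline\Omega$. For each such $D_0$
choose a curve in $B$ mapping birationally onto it, and let $D$ be their sum.

We claim that $D$ is Cartier along $\Sigma$. Over a corner, $B$ is analytically
$w^2=xy$ and $\Sigma$ is the part $x,y\ge0$. The local class group is $\ZZ/2$. Its
generator $x=w=0$ has one half-branch in $\Sigma$, while a principal divisor has an
even number. The half-branches of $D$ in $\Sigma$ correspond to those of the jump
locus of $\gamma$, whose number is even. This proves the claim.

Real line bundles on spheres are trivial. By the Stone--Weierstrass theorem,
$\OO(D)$ therefore has a rational section that is regular and nowhere zero on
$\Sigma$. Dividing the canonical section by it gives a function $s\in\RR(B)$ that
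changes sign on $\Sigma$ exactly along $D$. Put
\[\gamma'=\operatorname{cores}_{\RR(B)/K}\bigl(\alpha\cup(s)\bigr).\]
This class vanishes outside $\Omega$. At a general point of $\Omega$, its value is
the parity of the number of preimages with $s<0$. So it has the same jumps as
$\gamma$, and $\gamma=\gamma'$. Since $\alpha$ splits over the function field of
the generic quadric over $\RR(B)$, the class $\gamma'$ dies in $\RR(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{real}]
A smooth projective variety that is rational over $\RR$ has connected real locus.
Combine Theorem~\ref{main} with Proposition~\ref{realcycles}.
\end{proof}

\begin{remark}\label{example}
The real locus of the Fermat cubic is $\PP^4(\RR)$. With $\zeta$ a primitive cube
root of unity, this cubic contains the planes
\[P:\ x_0+x_1=x_2+x_3=x_4+x_5=0,\qquad
P_1:\ x_1+\zeta x_2=x_3+\zeta x_4=x_5+x_0=0,\]
and the conjugate $P_2$ of $P_1$. The planes $P_1$ and $P_2$ meet in a point and
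are disjoint from $P$. Let $X$ be a very general small real deformation preserving
the three classes. Then $X_\CC$ is rational, since $P_1\cdot Q=1$.

The lattice $\langle H,P,P_1+P_2\rangle$ has determinant $52$. It is primitive,
because no $M_{\tau,n}$ has determinant $13$, so it equals $A(X_\CC)^G$. On it,
\[\delta\bigl(xP+y(P_1+P_2)\bigr)=8x^2-4xy+20y^2\]
is always divisible by four. Hence $X$ is irrational over $\RR$.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AKM} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem{AT} N. Addington, R. Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. 163 (2014).
\bibitem{Am} M. Amer, \emph{Quadratische Formen \"uber Funktionenk\"orpern}, thesis, Mainz, 1976.
\bibitem{ABB} A. Auel, M. Bernardara, M. Bolognesi, \emph{Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems}, J. Math. Pures Appl. 102 (2014).
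\bibitem{ABBV} A. Auel, M. Bernardara, M. Bolognesi, A. V\'arilly-Alvarado, \emph{Cubic fourfolds containing a plane and a quintic del Pezzo surface}, Algebr. Geom. 1 (2014).
\bibitem{ACP} A. Auel, J.-L. Colliot-Th\'el\`ene, R. Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, Progr. Math. 320 (2017).
\bibitem{Bal} W. Balser, \emph{Formal power series and linear systems of meromorphic ordinary differential equations}, Springer, 2000.
\bibitem{Be} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. 48 (2000).
\bibitem{BW} O. Benoist, O. Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem{BKK} G. Bini, G. Kapustka, M. Kapustka, \emph{Symmetric locally free resolutions and rationality problems}, arXiv:2005.02092.
\bibitem{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
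\bibitem{CKKM} C. Camere, G. Kapustka, M. Kapustka, G. Mongardi, \emph{Verra four-folds, twisted sheaves, and their involutions}, IMRN (2019).
\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Descente galoisienne sur le second groupe de Chow: mise au point et applications}, Doc. Math., Merkurjev volume (2015).
\bibitem{CTL} J.-L. Colliot-Th\'el\`ene, M. Levine, \emph{Une version du th\'eor\`eme d'Amer et Brumer pour les z\'ero-cycles}, Dev. Math. 18 (2010).
\bibitem{EKM} R. Elman, N. Karpenko, A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, AMS, 2008.
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem{GI} S. Galkin, H. Iritani, \emph{Gamma conjecture via mirror symmetry}, Adv. Stud. Pure Math. 83 (2019).
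\bibitem{GvG} F. Galluzzi, B. van Geemen, \emph{Some families of birational cubic and Verra fourfolds}, arXiv:2611.15908.
\bibitem{Gu} J. Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.
\bibitem{Has99} B. Hassett, \emph{Some rational cubic fourfolds}, J. Algebraic Geom. 8 (1999).
\bibitem{Has00} B. Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000).
\bibitem{HT} B. Hassett, Yu. Tschinkel, \emph{Rationality of complete intersections of two quadrics over nonclosed fields}, Enseign. Math. 67 (2021).
\bibitem{IOOV} C. Ingalls, A. Obus, E. Ozman, B. Viray, \emph{Unramified Brauer classes on cyclic covers of the projective plane}, Progr. Math. 320 (2017).
\bibitem{It} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem{ItICM} H. Iritani, \emph{Gamma classes and quantum cohomology}, arXiv:2307.15938.
\bibitem{ItN} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.
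\bibitem{Kahn} B. Kahn, \emph{Applications of weight-two motivic cohomology}, Doc. Math. 1 (1996).
\bibitem{KRS} B. Kahn, M. Rost, R. Sujatha, \emph{Unramified cohomology of quadrics, I}, Amer. J. Math. 120 (1998).
\bibitem{KK} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, AMS, 1998.
\bibitem{KT} M. Kontsevich, Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. 217 (2019).
\bibitem{Kuz} A. Kuznetsov, \emph{Derived categories of cubic fourfolds}, Progr. Math. 282 (2010).
\bibitem{KP} A. Kuznetsov, Yu. Prokhorov, \emph{Rationality of Fano threefolds over non-closed fields}, Amer. J. Math. 145 (2023).
\bibitem{Lie} D. Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. 90 (1968).
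\bibitem{Lu} Y. Luke, \emph{The special functions and their approximations}, vol.~I, Academic Press, 1969.
\bibitem{OA} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, 2026.
\bibitem{Or} D. Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993).
\bibitem{Pe} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. 158 (2022).
\bibitem{Sab} C. Sabbah, \emph{Isomonodromic deformations and Frobenius manifolds}, Springer, 2007.
\bibitem{SaSh} F. Sanda, Y. Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020).
\bibitem{SS} Y. Shen, M. Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, arXiv:2502.08762.
\bibitem{Si} S. K. Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.
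\bibitem{Vo} C. Voisin, \emph{Some aspects of the Hodge conjecture}, Jpn. J. Math. 2 (2007).
\bibitem{YY} S. Yang, X. Yu, \emph{On lattice polarizable cubic fourfolds}, Res. Math. Sci. 10 (2023).
\bibitem{Zi} A. Zinger, \emph{The genus 0 Gromov--Witten invariants of projective complete intersections}, Geom. Topol. 18 (2014).
\end{thebibliography}
\end{document}
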